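\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\mf}{\mathfrak}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sd}{sd}

\begin{document}
\title{Rigidity for Sol and polycyclic groups under couplings with exponential moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statements of results}

Eskin, Fisher and Whyte proved in \cite{EFW2} that every finitely generated group quasi-isometric to $\Sol$ is virtually a lattice in $\Sol$. They conjectured in \cite{EFW1} that being virtually polycyclic is a quasi-isometry invariant. After further cases, among them those of Dymarz \cite{Dy} and Peng \cite{P}, the conjecture was recently proved in \cite{O}. We show here that both theorems remain true when the quasi-isometry is replaced by a random map whose stretching is unbounded, but has suitable exponential moments. Neither theorem is used in the proof.

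A {\em coupling} of finitely generated groups $\G$ and $\Lambda$ is a standard $\sigma$-finite measure space $\Omega$ with commuting free measure preserving actions of both groups, together with fundamental domains $\cX$ for $\Lambda$ and $\cY$ for $\G$ of finite positive measure. Each $\omega\in\Omega$ defines maps $\phi_\omega:\G\to\Lambda$ and $\psi_\omega:\Lambda\to\G$ by
$$\gamma^{-1}\omega\in\phi_\omega(\gamma)\cX,\qquad \lambda^{-1}\omega\in\psi_\omega(\lambda)\cY.$$
The coupling is {\em cobounded} if each of $\cX,\cY$ is covered by finitely many translates of the other. We write $|\cdot|$ for word length and consider the following conditions. Each is imposed both on $\phi$ over $\cX$ and on $\psi$ over $\cY$.
\begin{itemize}
\item[(E)] $\int_\cX\exp(t|\phi_\omega(\gamma)|)\,d\omega<\infty$ for all $t>0$ and all $\gamma$.
\item[(E1)] For every $t>0$ there is $C$ such that this integral is at most $Ce^{C|\gamma|}$ for all $\gamma$.
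\item[(E2)] $\int_\cX\exp(|\phi_\omega(\gamma)|^t)\,d\omega<\infty$ for all $t>0$ and all $\gamma$.
\end{itemize}
By a construction of Gromov and Shalom \cite{Sh}, quasi-isometric amenable groups have a cobounded coupling whose maps are uniformly Lipschitz. Such a coupling satisfies all three conditions. Our first result therefore contains the theorem of \cite{O}.

\begin{theorem}\label{thm:poly}
Let $\G$ be a finitely generated group which has a cobounded coupling with a virtually polycyclic group, satisfying either {\rm(E1)} or {\rm(E2)}. Then $\G$ is virtually polycyclic.
\end{theorem}

For $\Sol$ we need neither coboundedness nor any uniformity in $\gamma$.

\begin{theorem}\label{thm:sol}
Let $\G$ be a finitely generated group which has a coupling with a lattice in $\Sol$, satisfying {\rm(E)}. Then $\G$ is virtually a lattice in $\Sol$.
\end{theorem}

Rigidity under integrable couplings was proved for hyperbolic lattices by Bader, Furman and Sauer \cite{BFS}, and for groups of polynomial growth by Austin and Bowen \cite{Au}. Solvable groups of exponential growth are much more flexible, as Delabie, Koivisto, Le Ma\^itre and Tessera discovered \cite{DKLT}. In particular, by a theorem of Delabie, Koivisto and Tessera \cite[Theorem 1.11]{DKT}, lattices in $\Sol$ have cobounded couplings with lamplighter groups for which the inequality in (E1) holds for {\em some} $t>0$. Our moment conditions are therefore sharp, in the sense that ``all $t$'' cannot be weakened to ``some $t$'' in (E1) or in (E).

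\head{Remark.} We do not know whether (E) alone suffices in Theorem \ref{thm:poly}. The additional hypotheses are used only in \S\ref{sec:duality}.

\section{Quoted results and what has to be proved}

Theorem \ref{thm:poly} is deduced from the next two statements. In both, $\Lambda$ is virtually polycyclic.

\begin{theorem}\label{thm:ea}
Suppose $\G$ and $\Lambda$ have a coupling satisfying {\rm(E)}. Then a finite index subgroup of $\G$ has a homomorphism to a real vector space whose kernel is locally virtually nilpotent.
\end{theorem}

\begin{theorem}\label{thm:fp}
Suppose $\G$ and $\Lambda$ have a cobounded coupling satisfying {\rm(E1)} or {\rm(E2)}. Then $\G$ is of type $FP_\infty$. If $\G$ has a finite classifying space, then the graded group $H^*(\G,\Z\G)$ is a retract of $H^*_c(\R^n,\Z)$ for some $n$.
\end{theorem}

We quote three structure theorems.
\begin{itemize}
\item[(A)] A finite symmetric subset $E$ of a group with $|E^2|\le K|E|$ is covered by $C(K)$ cosets of a finite-by-nilpotent subgroup (Breuillard, Green and Tao \cite[Theorem 1.6 and Corollary 1.7]{BGT}).
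\item[(B)] An elementary amenable group of type $FP_\infty$ has a solvable subgroup of finite index with a finite classifying space (Kropholler \cite{K}, see \cite[Theorem 1.1]{KMN}).
\item[(C)] A solvable Poincar\'e duality group is polycyclic (Bieri \cite{Bi}).
\end{itemize}

\head{Proof of Theorem \ref{thm:poly}.} Passing to a finite index subgroup of either group changes $\phi$ and $\psi$ by a bounded amount, and so preserves the hypotheses. By Theorems \ref{thm:ea} and \ref{thm:fp} and by (B), we may assume that $\G$ is solvable and has a finite classifying space. Then $H^*(\G,\Z\G)\ne0$ \cite[VIII.6.7]{Br1}. By Theorem \ref{thm:fp} it is a single copy of $\Z$. So $\G$ is a Poincar\'e duality group, and (C) applies. \qed

\head{Remarks on the proof.} The study of stationary random maps through reduced cohomology goes back to \cite{Sh}. From \cite{O} we take the use of a Cartan subgroup and a linear slope on heights, the idea of constraining heights by the volume that paths can reach, and the passage through elementary amenability and duality. The main estimate of \cite{O}, as of \cite{EFW2}, is a bound on the error in height at {\em every} point, and no such bound holds for our maps. We bound the error only in probability. This is enough to construct sets of bounded doubling in $\G$, to which we apply (A). For Theorem \ref{thm:sol} we compute the area enclosed by the images of the quadrilaterals of Eskin, Fisher and Whyte, and deduce that the boundary maps are affine.

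\head{Recommendation to the reader.} On first reading one may take $G=\Sol$ in \S\S\ref{sec:prelim}--\ref{sec:ea}. Then $N=R=\R^2$, $D$ is the vertical axis, and boxes are thickened horizontal squares. Sections \ref{sec:ea}, \ref{sec:duality} and \ref{sec:sol} are independent of one another.

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{The model group}

After passing to finite index, $\Lambda$ is a cocompact lattice in a simply connected solvable Lie group \cite[Theorem 4.28]{Ra}. There is then a connected solvable Lie group $\tilde G$ containing, as closed cocompact subgroups, both $\Lambda$ and a simply connected group $G$ whose adjoint representation is triangular over $\R$ \cite[\S2]{C}. Since $\tilde G$ is amenable and unimodular, $G$ is unimodular. For a lattice in $\Sol$ we take $G=\tilde G=\Sol$.

We recall some standard structure, see \cite{C,CT,Os}. Let $N$ be the nilradical of $G$. The {\em height} is the projection $\pi$ to the vector space $W=G/N$. A Cartan subgroup $D$ is nilpotent, and decomposes the Lie algebra into generalized weight spaces $\mf g=\bigoplus\mf g_\alpha$ with $\mf g_0=\mf d$. The weights lie in $W^*$ and span it, and their sum with multiplicities is zero. The $\mf g_\alpha$ with $\alpha\neq0$ generate the Lie algebra $\mf r$ of a normal subgroup $R\subset N$, and $G=RD$. We lift $W$ linearly to $\mf d$, and write $a(w)\in D$ for the exponential of the lift of $w$.

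Fix left invariant Riemannian metrics. Let $|g|$ be the distance to $e$ in $G$, and $|d|_D$ the intrinsic distance in $D$. Then
\begin{equation}\label{eq:ad}
\|\Ad(d)|_{\mf g_\alpha}\|\le C(1+|d|_D)^Ce^{\alpha(\pi d)}.
\end{equation}
Choose a basis $X_1,\dots,X_k$ of $\mf n$ from the weight spaces. The members of weight zero span $\mf d\cap\mf n\supset[\mf d,\mf d]$. We take them adapted to the lower central series of $\mf d$, and let $j_i$ be the depth of $X_i$ in that series. Up to multiplicative and additive constants,
\begin{equation}\label{eq:length}
|\exp Y|\approx\log(1+|Y|),\qquad \Big|\exp\sum y_iX_i\Big|_D\approx\max|y_i|^{1/j_i}
\end{equation}
for $Y\in\mf r$ and $\sum y_iX_i\in\mf d\cap\mf n$. The second estimate is the ball-box estimate, which holds in any simply connected nilpotent group.

A {\em chain} is a finite sequence $g_0,\dots,g_m$ whose steps $g_{i-1}^{-1}g_i$ lie in a fixed bounded set. Write each step as $r_i\delta_i$ with $r_i\in R$ and $\delta_i\in D$ bounded, and put $d_i=\delta_1\cdots\delta_i$. If $g_0=e$, then
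\begin{equation}\label{eq:chain}
g_m=\Big(\prod_{i=1}^m d_{i-1}r_id_{i-1}^{-1}\Big)d_m,\qquad \pi d_i=\pi g_i,\qquad |d_i|_D=O(m).
\end{equation}

\begin{lemma}\label{lem:model}
\begin{itemize}
\item[{\rm(i)}] For fixed $\epsilon>0$ and large $L$, points $d,d'\in D$ at intrinsic distance $O(L)$ are joined by a chain in $D$ with $O_\epsilon(L)$ steps, whose heights are within $\epsilon L$ of the segment $[\pi d,\pi d']$.
\item[{\rm(ii)}] There are finitely many surjections $q_i:G\to\Aff^+(\R)$, with linear parts $e^{\alpha_i\circ\pi}$, such that the $\alpha_i$ span $W^*$ and $\sum c_i\alpha_i=0$ for some $c_i>0$.
\item[{\rm(iii)}] Each ball of radius $r$ in $G$ contracts in the concentric ball of radius $C(r+1)$.
\end{itemize}
\end{lemma}

\head{Proof.} For (i), write $d^{-1}d'=\exp(Y/m)^ma(w)$ with $Y\in\mf d\cap\mf n$. By (\ref{eq:length}), $|\exp(Y/m)|_D$ is an arbitrarily small multiple of $L$ if $m$ is a large constant.

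For (ii), let the $\alpha_i$ be the weights of $\mf r/[\mf r,\mf r]$. They are nonzero, so $\mf g/[\mf r,\mf r]$ is the semidirect product of this space with the image of $\mf d$. A one dimensional quotient of the $\alpha_i$ weight space gives $q_i$. Every weight of $\mf g$ is a nonnegative combination of the $\alpha_i$, which gives the other claims.

For (iii), lift $\mf g/\mf r$ linearly to $\mf d$, respecting the lower central series. Each $g$ is uniquely $\exp(Y)\exp(Y')$ with $Y\in\mf r$ and $Y'$ in the lift. By (\ref{eq:length}) and the ball-box estimates in $D$ and $G/R$, the points $\exp(tY)\exp(tY')$, $0\le t\le1$, have length $O(|g|+1)$. \qed

\subsection{Boxes}

Call $w\in W$ {\em regular} if no nonzero weight vanishes on it. In this subsection $L$ is large and $h/L$ lies in a fixed compact set of regular vectors. For a weight $\alpha\ne0$, let $h_\alpha=\pm h$, with the sign for which $\alpha(h_\alpha)>0$. Put
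$$X_i(h,L)=\begin{cases}\Ad(a(h_\alpha))X_i&\text{if $X_i$ has weight }\alpha\neq0,\\ L^{j_i}X_i&\text{if $X_i$ has weight }0.\end{cases}$$
Let $\mf B=\mf B(h,L)\subset\mf n$ be the symmetric convex hull of these vectors and all their iterated brackets, and let $V=V(h,L)$ be its volume. We define the {\em box}
$$B(h,L;M)=\exp(M\mf B)\cdot\{a(u):|u|\le M\}.$$
Its volume is $C_MV$.

A family of random points is {\em $V$-spread} if for every $\epsilon>0$ there is $\delta>0$, the same for the whole family, such that sets of volume at most $\delta V$ have probability at most $\epsilon$. The {\em sample point} of the box is
$$q(h,L)=\Big(\prod_{l=1}^k\prod_{i=1}^k\exp\big(s_{li}X_i(h,L)\big)\Big)g,$$
where the $s_{li}$ are uniform in $[-1,1]$, $g$ is uniform in the unit ball of $G$, and all are independent.

\begin{lemma}\label{lem:box}
The following hold, with $M'$ depending on $M$ but not on $(h,L)$.
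\begin{itemize}
\item[{\rm(i)}] Any compact subset of $N$ lies in $\exp\mf B$ for large $L$. The square and the inverse of $B(h,L;M)$ lie in $B(h,L;M')$.
\item[{\rm(ii)}] Let $(g_i)$ be a chain from $e$ to $n\in N$ with at most $ML$ steps. Suppose that, with $C$ as in {\rm(\ref{eq:ad})},
\begin{equation}\label{eq:cost}
\sum_i\sum_{\alpha\ne0}(1+|\pi g_i-h_\alpha|)^Ce^{\alpha(\pi g_i-h_\alpha)}\le M.
\end{equation}
Then $n\in\exp(M'\mf B)$.
\item[{\rm(iii)}] The sample points are $V$-spread.
\item[{\rm(iv)}] For $w$ in an open conull subset of $W$ there are $\rho_w\in W^*$ and $\kappa_w\in\R$ such that
$$\log V(h,L)=\rho_w(h)+\kappa_w\log L+O(1)$$
whenever $h/L$ is near $w$. The $\rho_w$ form a finite spanning subset of $W^*$.
\end{itemize}
\end{lemma}

We call the vectors $w$ in (iv) {\em generic}.

\head{Proof.} The norm with unit ball $\mf B$ satisfies $\|[X,Y]\|\le\|X\|\|Y\|$. Since $\mf n$ is nilpotent, the Campbell--Hausdorff formula bounds $\|\log\prod\exp Y_i\|$ in terms of $\sum\|Y_i\|$ alone. Euclidean unit vectors of $\mf g_\alpha$, $\alpha\neq0$, have norm at most $e^{-cL}$ for some $c>0$. Taking brackets, the same is true in all of $\mf r$. If $d_0\in D\cap N$ and $|d_0|_D=O(L)$, then $\|\log d_0\|=O(1)$ by (\ref{eq:length}), so $\Ad(d_0)$ has bounded norm. Any $d\in D$ with $|d|_D=O(L)$ has the form $d_0a(h_\alpha)a(\pi d-h_\alpha)$ with such a $d_0$. By (\ref{eq:ad}), for $Y\in\mf g_\alpha$,
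\begin{equation}\label{eq:conj}
\|\Ad(d)Y\|\le O(1)\,(1+|\pi d-h_\alpha|)^Ce^{\alpha(\pi d-h_\alpha)}|Y|.
\end{equation}

For bounded $u$, the automorphism $\Ad(a(u))$ takes each $X_i(h,L)$ to a vector of bounded norm. This follows from (\ref{eq:conj}) in nonzero weight, and from the invariance of the lower central series in weight zero. So it has bounded norm, and (i) follows.

For (ii), use (\ref{eq:chain}) and split each $\log r_i$ into weight components. After conjugation, those of nonzero weight have bounded total norm by (\ref{eq:cost}) and (\ref{eq:conj}). Those of weight zero lie in $\mf r$ and have Euclidean length polynomial in $L$, so their total norm tends to zero. The last factor $d_m$ lies in $D\cap N$ and has length $O(L)$.

For (iii), choose among the brackets a basis of maximal determinant. This determinant is comparable to $V$. By Cramer's rule all brackets have bounded coordinates in this basis, so the structure constants are bounded. Given any sequence of pairs $(h,L)$, pass to a subsequence on which the same brackets are chosen and all these coordinates converge. The limit is a nilpotent Lie algebra, generated by the limits of the $X_i(h,L)$. In exponential coordinates the product maps in the variables $s_{li}$ converge as polynomials. The limit map is a submersion almost everywhere, since the Zariski closure of the partial products is irreducible, and each pass through the generators raises its dimension until it is the whole group. Hence, after discarding a set of parameters of small measure, the products have uniformly bounded densities in these coordinates. So they are $V$-spread in $N$, and multiplying by $g$ gives (iii).

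For (iv), $V$ is comparable to the largest determinant of $k$ brackets. On each component of the regular set, such a determinant is $e^{\rho(h)}P(h,L)$ with $\rho$ linear and $P$ a polynomial. Discard those which vanish identically. We obtain the formula at each $w$ where distinct $\rho$ take distinct values and the leading coefficients in $L$ of all the $P(Lw,L)$ are nonzero. The determinant of the $X_i(h,L)$ themselves shows that $\rho_w(w)\ge\sum_\alpha|\alpha(w)|\ge c|w|$. Letting $w$ tend to any nonzero vector, we see that the finitely many $\rho_w$ do not all vanish on it. \qed

\subsection{Random maps}

We first replace $\Lambda$ by $G$. Choose Borel maps $r:\tilde G\to G$ and $r':\tilde G\to\Lambda$, equivariant under left multiplication by $G$ and $\Lambda$ respectively, which move points a bounded distance. On $\hat\Omega=(\tilde G\times\Omega)/\Lambda$, where $[x\lambda,\omega]=[x,\lambda\omega]$, the groups $G$ and $\G$ have commuting measure preserving actions. Put
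$$\phi_{[x,\omega]}(\gamma)=r(x\phi_\omega(\gamma)),\qquad\psi_{[x,\omega]}(p)=\psi_\omega(r'(x^{-1}p)).$$
From now on $\omega$ denotes a point of $\hat\Omega$. The maps $\phi_\omega:\G\to G$ and $\psi_\omega:G\to\G$ satisfy
$$\phi_{g\gamma\omega}(\gamma')=g\phi_\omega(\gamma^{-1}\gamma'),\qquad\psi_{g\gamma\omega}(p)=\gamma\psi_\omega(g^{-1}p).$$
We identify $\hat\Omega/G$ with $\hat\cX=\{\phi_\omega(e)=e\}$, and $\hat\Omega/\G$ with $\hat\cY=\{\psi_\omega(e)=e\}$. Both have finite invariant measures. Under (E), $|\phi_\omega(\gamma)|$ on $\hat\cX$ and $\sup_{|p|\le C}|\psi_\omega(p)|$ on $\hat\cY$ have all exponential moments.

For bounded $B\subset G$, the integral of $\#\phi_\omega^{-1}(B)$ over $\hat\cY$ is the measure of $B\hat\cX$, which is finite. Likewise $\Vol\psi_\omega^{-1}(\gamma)$ is integrable over $\hat\cX$. So for almost every $\omega$, preimages of bounded sets have finite size. This uses only equivariance.

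Let $\Sigma=(\hat\Omega\times\hat\Omega)/\G$. It has an action of $G\times G$, and each point defines two maps of $G$ to itself,
$$\Phi=\phi_\omega\circ\psi_{\omega'},\qquad\Phi'=\phi_{\omega'}\circ\psi_\omega.$$
The first copy of $G$ acts on the target of $\Phi$ and the second on its source. For $\Phi'$ the roles are reversed. The quotient of $\Sigma$ by the first copy is $\Xi=\hat\cX\times\hat\cY$, which we normalize to be a probability space. The second copy acts on $\Xi$, and $p\mapsto\Phi(e)^{-1}\Phi(p)$ is a cocycle over this action. Since the two coordinates of $\Xi$ are independent, $d(\Phi(p),\Phi(p'))$ is bounded in $L^2$ when $d(p,p')$ is bounded.

\head{Terminology.} A random function of $p\in G$ is {\em stationary} if it has the form $U(p^{-1}\xi)$, $\xi\in\Xi$, with $U$ measurable. We write $O_P(1)$ for a tight family of random variables and $o_P(1)$ for one tending to zero in probability. The values of a stationary function are $O_P(1)$. These notions depend only on the measure class. So they can be used for $\Phi$ and $\Phi'$ together, by fixing a probability measure on $\Sigma$ equivalent to the invariant one.

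The next lemma is a form of Bowen's counting argument, from the appendix to \cite{Au}.

\begin{lemma}\label{lem:count}
Let $p$ belong to a $V$-spread family of random points independent of $\Phi$. For every $\epsilon>0$ there is $c>0$ such that, with probability at least $1-\epsilon$, the map $\Phi$ has the following property. Any set which contains $\Phi(p)$ with conditional probability at least $1/2$ has a unit neighborhood of volume at least $cV$. The same holds for $\phi$ and $\psi$, with counting measure on $\G$.
\end{lemma}

\head{Proof.} The volume $\mu(p)$ of the preimage of the unit ball about $\Phi(p)$ is finite and stationary. Choose $M$ with $P(\mu>M)\le\epsilon/4$. With probability $1-\epsilon$, the conditional probability that $\mu(p)>M$ is at most $1/4$. The points with $\mu(p)\le M$ which map to the given set then have volume at least $\delta V$. A maximal $1$-separated subset of their image has at least $\delta V/M$ elements. \qed

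\begin{lemma}[cf.\ \cite{MS}]\label{lem:tight}
A cocycle with values in $W$, over a probability preserving action, is a coboundary if its values form a tight family.
\end{lemma}

\head{Proof.} Consider the skew product action, and the $L^2$ function equal to a fixed Gaussian density on every fiber. The vector of least norm in the closed convex hull of its orbit is invariant. By tightness it is a probability density on almost every fiber. Its coordinatewise lower median is a transfer function. \qed

\medskip
The last lemma is the argument of Furman \cite{F}, see also \cite{BFS}.

\begin{lemma}\label{lem:furman}
Let $G$ act affinely on a finite dimensional vector space $U$, with image containing all translations. Let $F:\Sigma\to\Aff(U)$ be measurable, with $F(g\omega,g'\omega')=gF(\omega,\omega')g'^{-1}$. Then the linear part of $F$ has the form $\Theta(\omega)\Theta(\omega')^{-1}$, where $\Theta$ is $G$-equivariant and $\Theta(\gamma\omega)=\Theta(\omega)\varrho(\gamma)^{-1}$ for a homomorphism $\varrho$. If some element of $G$ has no eigenvalue of modulus one on $U$, the same is true of $F$ itself.
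\end{lemma}

\head{Proof.} The function $F(\omega,\omega'')^{-1}F(\omega,\omega')F(\omega',\omega'')$ on $\hat\Omega^3$ is invariant under $\G$ and the first two copies of $G$, and is conjugated by the third. It therefore pushes the measure on $\hat\cX\times\hat\cX\times\hat\cY$ to a finite measure on $\Aff(U)$ invariant under conjugation by $G$. Conjugating $x\mapsto Bx+b$ by the translation $u$ adds $(I-B)u$ to $b$. By Poincar\'e recurrence, $B=I$ almost everywhere. Under the additional hypothesis, recurrence also gives $b=0$.

Now fix a generic $\omega_0$, and let $\Theta(\omega)$ be $F(\omega,\omega_0)$ or its linear part. Invariance under $\G$ shows that $\Theta(\gamma\omega)^{-1}\Theta(\omega)$ is almost everywhere a constant $\varrho(\gamma)$. \qed

\section{The map on heights}\label{sec:height}

In this section we assume (E) and $W\neq0$, and write $Z=\pi\circ\Phi$.

\begin{theorem}\label{thm:height}
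There are a finite group $\mathcal A\subset GL(W)$ and a measurable $G\times G$-equivariant map $F:\Sigma\to\mathcal A\ltimes W$. In particular $Z(p)-F(\pi p)$ is stationary.
\end{theorem}

Until the end of the proof we work on one ergodic component of $\Sigma$, so that $G$ is ergodic on $\Xi$. Each $\mf g_\alpha$ with $\alpha\ne0$ is contracted by an element of $D$. By Mautner's lemma, $D$ is ergodic as well.

\subsection{The slope}

A chain is {\em admissible} at scale $L$ if it has $O(L)$ steps, all but a bounded number of which lie in $D$. Its {\em image path} joins the images of consecutive points by geodesics.

\begin{lemma}\label{lem:slope}
There is $A\in GL(W)$ such that, uniformly over admissible chains $(p_i)$,
$$\max_i|Z(p_i)-Z(p_0)-A(\pi p_i-\pi p_0)|=o_P(L).$$
The image path has length $O_P(L)$, and its longest geodesic piece has length $o_P(L)$.
\end{lemma}

\head{Proof.} The mean of $Z(p)-Z(e)$ is a continuous homomorphism $A_0:G\to W$. A unitary representation of a nilpotent group without invariant vectors has zero reduced first cohomology \cite{Gu}, so its cocycles grow sublinearly. Hence
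$$\|Z(d)-Z(e)-A_0(d)\|_2=o(|d|_D)\qquad(d\in D).$$
With $A_0$ in place of $A\pi$, this gives the required estimate at each single index. Cut the chain into $O(1/\delta)$ blocks of $\delta L$ steps. The image of each block has length $O(\delta L)$ in $L^2$, so the longest has length $O(\delta^{1/2}L)$ in $L^2$. Letting $\delta\to0$ proves all the estimates, still with $A_0$.

Suppose that $Y\in\mf d$ is killed by $A_0$ but not by $\pi$. Then $\operatorname{ad}Y$ has an eigenvector $X$ with eigenvalue $c>0$. Take $s$ uniform in $[0,1]$ and $g$ uniform in the unit ball. The points
$$\exp(LY)\exp(sX)\exp(-LY)g=\exp(se^{cL}X)g$$
are $e^{cL}$-spread. With $\Phi(e)=e$, their images are reached by paths of length $O_P(L)$ and height $o_P(L)$. By (\ref{eq:ad})--(\ref{eq:chain}), they lie within $o_P(L)$ of a ball of radius $O_P(L)$ in $D$. This set has volume $e^{o_P(L)}$, contradicting Lemma \ref{lem:count}.

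So $\ker A_0\subset\ker\pi$ in $\mf d$. Both maps take values in $W$ and $\pi$ is onto, so the kernels agree. Both maps vanish on $R\subset[G,G]$. Thus $A_0=A\pi$ with $A$ invertible. \qed

\medskip
For fixed $d\in D$, the ergodic theorem and the Borel--Cantelli lemma now give, almost surely as $j\to\infty$,
\begin{equation}\label{eq:ray}
Z(pd^j)-Z(p)=jA\pi d+o(j),\qquad d(\Phi(pd^j),\Phi(pd^{j+1}))=o(j).
\end{equation}
By stationarity, for each $\epsilon>0$ the errors are at most $\epsilon j+O_P(1)$ for all $j$ at once, uniformly in $p$.

\subsection{Boundary functions and level sets}\label{sec:boundary}

Fix one of the surjections $q=q_i$ of Lemma \ref{lem:model}(ii), and put $\ell=\alpha_i\circ A\ne0$. Write $q(\Phi(p))$ as $x\mapsto e^{b(p)}x+t(p)$, so that $b=\alpha_i\circ Z$. We have
$$|t(p)-t(p')|\le\exp\big(b(p)+Cd(\Phi(p),\Phi(p'))+C\big).$$
If $d\in D$ and $\ell(\pi d)<0$, then by (\ref{eq:ray}) the limit
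$$f(p)=\lim_{j\to\infty}t(pd^j)$$
exists almost surely. We call $f$ the {\em boundary function} of $q$. By stationarity, $Q=\{g:f(g)=f(e)\text{ almost surely}\}$ is a subgroup, and $f(pg)=f(p)$ almost surely for $g\in Q$.

\begin{lemma}\label{lem:boundary}
The function $f$ does not depend on $d$. The group $Q$ contains $D$, and contains $\exp\mf g_\beta$ unless $\beta$ is a positive multiple of $\ell$. Moreover $Q\ne G$.
\end{lemma}

\head{Proof.} Let $d'$ be another choice and let $d''\in D$. By Lemma \ref{lem:model}(i), $d^j$ and $d''d'^j$ are joined by a chain in $D$ with $O(j)$ steps on which $\ell\circ\pi\le-cj$. By Lemma \ref{lem:slope}, $t$ changes along it by at most $e^{-cj+o_P(j)}$. This proves the first claim, and also that $D\subset Q$.

If $\beta\neq0$ is not a positive multiple of $\ell$, choose $d$ with $\ell(\pi d)<0<\beta(\pi d)$. For $X\in\mf g_\beta$ the points $d^j$ and $\exp(X)d^j$ stay at bounded distance, so the limits agree.

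If $Q=G$, the constant value of $f$ is a function on $\Sigma$ which is invariant under the source group and equivariant under the target group. The quotient by the source group has finite measure. We would get a finite measure on $\R$ invariant under $\Aff^+(\R)$, which is impossible. \qed

\begin{proposition}\label{prop:level}
The family $Z(n)-Z(e)$, $n\in N$, is tight.
\end{proposition}

\head{Proof.} Keep the notation above. Among the subalgebras which contain $\mf d$ and the spaces $\mf g_\beta$ of Lemma \ref{lem:boundary}, and whose connected subgroups lie in $Q$, let $\mf q$ be maximal. Then $\mf q\ne\mf g$. By triangularity $\mf q$ preserves a line in $\mf g/\mf q$, which is spanned by some $X\in\mf n$. The subalgebra $\mf q\cap\mf n$ acts nilpotently, so it kills this line. Hence $\exp(\R X)$ normalizes $Q_N=\exp(\mf q\cap\mf n)$.

Consider the stationary functions
$$\Delta_s(p)=e^{-b(p)}\big(f(p\exp sX)-f(p)\big).$$
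As $\mf q+\R X$ is a subalgebra, maximality shows that some event $\{\Delta_s(e)\ne0\}$ has positive probability. For $d\in D$ we have $d\exp(sX)\in\exp(s'X)Q_Nd$ for some $s'$, so $D$ permutes these events. By ergodicity, countably many of them, with parameters $s_1,s_2,\dots$, cover almost all of $\Xi$. Let $\Delta(p)$ be the first nonzero $\Delta_{s_j}(p)$.

For $n\in Q_N$ we have $f(n)=f(e)$ and $f(n\exp sX)=f(\exp sX)$. Therefore
$$e^{b(n)}\Delta(n)=e^{b(e)}\Delta(e).$$
Since $\log|\Delta|$ is stationary, $b(n)-b(e)$ is tight on $Q_N$.

Now let $Y\in\mf g_\beta\cap\mf n$ for any weight $\beta$. We have shown that $\alpha_i(Z(n)-Z(e))$ is tight on $\exp(\R Y)$, unless $\beta$ is a positive multiple of $\alpha_i\circ A$. The exceptional $\alpha_i$ lie on one open ray. By the relation $\sum c_i\alpha_i=0$, they are in the span of the others. So the others span $W^*$, and $Z(n)-Z(e)$ is tight on $\exp(\R Y)$. Finally, $N$ is a product of finitely many such one parameter subgroups. \qed

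\medskip
By Lemma \ref{lem:tight}, applied to $N$, there is a random function $H:W\to W$ such that
\begin{equation}\label{eq:H}
Z(p)-H(\pi p)\quad\text{is stationary.}
\end{equation}
Let $H'$ be the corresponding function for $\Phi'$. It remains to show that $H$ can be taken affine.

\subsection{Images of boxes}

Fix $w_1,w_2\in W$ such that $w=(w_1-w_2)/2$ and $Aw$ are regular. For a large integer $L$ put $x_i=Lw_i$, $h=Lw$ and $p_0=a((x_1+x_2)/2)$, and let
$$h'=\frac{H(x_1)-H(x_2)}2,\qquad v=Z(p_0)-\frac{H(x_1)+H(x_2)}2.$$
By Lemma \ref{lem:slope}, $h'=Ah+o_P(L)$ and $v=o_P(L)$.

\begin{lemma}\label{lem:image}
Translate the target so that $\Phi(p_0)=a(v)$. There is $M=O_P(1)$ such that the unit ball about $\Phi(p_0q(h,L))$ lies in
$$\exp(M\mf B(h',L))\cdot\{a(u):|u-v|\le M\}.$$
\end{lemma}

\head{Proof.} We join $p_0$ to $p_0q(h,L)$ by an admissible chain, one factor of the sample point at a time. For a factor of nonzero weight, take $L$ steps equal to $a(\pm w)$, one bounded step in $N$, and $L$ steps back. For a factor of weight zero use Lemma \ref{lem:model}(i), with a small fixed $\epsilon$.

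Let $y$ be in the unit ball about the endpoint of the image path. By Proposition \ref{prop:level}, $\pi y=v+O_P(1)$. Extend the image path by $o_P(L)$ at both ends, so that it starts at $e$ and ends at $ya(-\pi y)\in N$, and subdivide it into $O_P(L)$ steps of length at most one. By Lemma \ref{lem:box}(ii), it suffices to show that the sum (\ref{eq:cost}) for $h'$ is $O_P(1)$.

The extensions and the factors of weight zero have height at most $C\epsilon L+o_P(L)$. Their contribution is exponentially small. The rest of the source chain consists of boundedly many segments of $L$ steps, each with one end at height $x_1$ or $x_2$. Consider the case of $x_1$, the other being symmetric. By (\ref{eq:H}), the image of this end has height $h'+O_P(1)$. By (\ref{eq:ray}), the $j$th step from this end contributes at most $\epsilon j+O_P(1)$ points, whose heights are within $2\epsilon j+O_P(1)$ of $h'-jAw$. For weights with $\alpha(Aw)>0$, the terms of (\ref{eq:cost}) decay geometrically in $j$, with a factor $O_P(1)$. For the other weights they are exponentially small in $L$. \qed

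\head{Proof of Theorem \ref{thm:height}.} Lemmas \ref{lem:box}(iii), \ref{lem:count} and \ref{lem:image} give
\begin{equation}\label{eq:vol}
\log V\Big(\frac{H(x_1)-H(x_2)}2,L\Big)\ge\log V\Big(\frac{x_1-x_2}2,L\Big)-O_P(1).
\end{equation}
This holds for almost every $(w_1,w_2)$. By dominated convergence it also holds when $(x_1,x_2)/L$ is uniform in any fixed bounded open set. The same applies to $H'$, and we use this to reverse the inequality.

Let $w$ and $Aw$ be generic, and let $x_1/L$ and $x_2/L$ be independent and uniform in small balls about $w$ and $-w$. Take $g_1,g_2$ independent and uniform in the unit ball of $G$, and put $y_i=\pi(\Phi(a(x_i))g_i)$. Then
\begin{equation}\label{eq:inverse}
y_i=H(x_i)+O_P(1),\qquad H'(y_i)=x_i+O_P(1),
\end{equation}
the latter because $H'(\pi(\Phi(p)g))-\pi p$ is stationary in $p$. Also $|y_i|\le CL$ with probability tending to one.

Fix a point of $\Sigma$ and restrict to the event $|H'(y_i)-x_i|\le M$. Then $y_i$ confines $x_i$ to a ball of radius $M$, and $\pi g_i$ has bounded density. So on this event $(y_1,y_2)$ has density at most $C_ML^{-2\dim W}$. It follows that (\ref{eq:vol}) for $H'$ holds at the random pair $(y_1,y_2)$. By (\ref{eq:inverse}) and Lemma \ref{lem:box}(iv), this is the reverse of (\ref{eq:vol}).

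Put $u(x)=\rho_{Aw}(H(x))-\rho_w(x)$. We have proved that
$$u(x_1)-u(x_2)=2(\kappa_w-\kappa_{Aw})\log L+O_P(1).$$
For fixed $x\in W$, the laws of $x_1+x$ and $x_1$ approach each other in total variation as $L\to\infty$. So $u(x_1+x)-u(x_1)$ is tight, with limiting bounds independent of $x$. By stationarity it has the law of $u(x)-u(0)$. Hence this last family is tight.

Lemma \ref{lem:slope} now forces $\rho_{Aw}\circ A=\rho_w$. So $A$ belongs to the finite group $\mathcal A$ of linear maps permuting the forms $\rho_w$. Since these forms span $W^*$, the cocycle $Z(p)-Z(e)-A\pi p$ is tight on $G$.

We return to the whole of $\Sigma$, where $A$ is a measurable invariant function. The cocycle is tight on almost every ergodic component, hence tight. By Lemma \ref{lem:tight} it equals $U(p)-U(e)$ with $U$ stationary. We take $F(x)=Ax+Z(e)-U(e)$. \qed

\section{Proof of Theorem \ref{thm:ea}}\label{sec:ea}

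If $W=0$, then $G$ is nilpotent. Integrable couplings preserve growth \cite[Appendix]{Au}, so $\G$ is virtually nilpotent by Gromov's theorem. We assume $W\ne0$.

\head{The homomorphism.} Apply Lemma \ref{lem:furman} to the map $F$ of Theorem \ref{thm:height}. We get a $G$-invariant map $\Theta:\hat\Omega\to\mathcal A$ and a homomorphism $\varrho:\G\to\mathcal A$. Replace $\G$ by $\ker\varrho$ and $\hat\Omega$ by a level set of $\Theta$ of positive measure, changing $\psi$ by a bounded amount. Now every $F$ is a translation.

For independent $\omega,\omega'\in\hat\cX$, equivariance shows that $\pi\phi_\omega(\gamma)-F(\pi\phi_{\omega'}(\gamma))$ is stationary in $\gamma$. So $\pi\phi_\omega(\gamma)-\pi\phi_{\omega'}(\gamma)$ is tight. By independence, $\pi\phi_\omega(\gamma)-m(\gamma)$ is tight, where $m(\gamma)$ is a coordinatewise median. The cocycle identity then bounds $m(\gamma\gamma')-m(\gamma)-m(\gamma')$. Couplings preserve amenability \cite{F}, so $m$ is at bounded distance from a homomorphism $\chi:\G\to W$.

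By Lemma \ref{lem:tight}, $\pi\phi_\omega(\gamma)-\chi(\gamma)=U(\gamma)-U(e)$ with $U$ stationary. Then
$$c_\omega(\gamma)=a(U(e))\,\phi_\omega(\gamma)\,a(U(\gamma))^{-1}$$
is a cocycle of height exactly $\chi(\gamma)$. It comes from another equivariant family of maps $\G\to G$, so Lemma \ref{lem:count} applies to it.

\head{Sets of bounded doubling.} Fix a regular $w$, and put $V_L=V(Lw,L)$ and $q_L=q(Lw,L)$. Apply Lemma \ref{lem:image} on each ergodic component, with $H=F$ and $w_1=-w_2=w$. Here $h'=h$ and $v=O_P(1)$. Together with Lemma \ref{lem:box}(i), this gives a constant $M\ge1$ such that, for large $L$,
$$c_\omega(\psi_{\omega'}(q_L))\in B_L:=B(Lw,L;M)\cup B(Lw,L;M)^{-1}$$
with probability at least $0.99$. Here $\omega\in\hat\cX$, $\omega'\in\hat\cY$ and $q_L$ are independent. Define the symmetric set
$$E_L=\{\gamma\in\G:P(c_\omega(\gamma)\in B_L)\ge0.9\}.$$

By independence and Markov's inequality, $\psi_{\omega'}(q_L)\in E_L$ with probability at least $0.9$. Lemma \ref{lem:count} for $\psi$ gives $|E_L|\ge C^{-1}V_L$.

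If $\gamma\in E_L^2$, the cocycle identity gives $c_\omega(\gamma)\in B_L^2$ with probability at least $0.8$. The unit neighborhood of $B_L^2$ has volume $O(V_L)$. Apply Lemma \ref{lem:count} to $c_\omega$ and a uniform point of any finite subset of $E_L^2$. We get $|E_L^2|\le CV_L$. Therefore
$$|E_L^2|\le C^2|E_L|\qquad\text{for all large }L.$$

\head{The kernel.} By (A) there is an integer $m_0$ such that each of these sets $E_L$ is covered by $m_0$ left cosets of a finite-by-nilpotent subgroup $\G_L$. If $\gamma\in\ker\chi$, then $c_\omega(\gamma)\in N$ almost surely. By Lemma \ref{lem:box}(i), $\gamma\in E_L$ for all large $L$.

Let $S\subset\ker\chi$ be finite and symmetric with $e\in S$, and choose $L$ with $S^{m_0}\subset E_L$. The number of cosets in $S^j\G_L$ increases strictly with $j$ until it stabilizes, and it is at most $m_0$ for $j=m_0$. So $\langle S\rangle\cap\G_L$ has finite index in $\langle S\rangle$. Thus $\langle S\rangle$ is virtually nilpotent. \qed

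\section{Proof of Theorem \ref{thm:fp}}\label{sec:duality}

We treat the two hypotheses together, using nondecreasing functions of $r\geq0$. Under (E1), a {\em control} is a function bounded by some $C(r+1)$, and a function is {\em negligible} if it is $o(r)$. Under (E2), a control is a function of polynomial growth, and a function is negligible if it is $O(r^\epsilon)$ for every $\epsilon>0$. In either case controls are closed under composition, and a negligible function composed with a control, in either order, is negligible.

\begin{lemma}\label{lem:control}
There are maps $\phi:\G\to G$ and $\psi:G\to\G$, with both composites at bounded distance from the identity, such that the following hold for $\phi$, and likewise for $\psi$.
\begin{itemize}
\item[{\rm(i)}] $|\phi(\gamma)|\le\theta(|\gamma|)$ for some control $\theta$.
\item[{\rm(ii)}] For each negligible $\eta$ there is a negligible $\eta'$ such that $|\gamma|\le r$ and $d(\gamma,\gamma')\le\eta(r)$ imply $d(\phi(\gamma),\phi(\gamma'))\le\eta'(r)$.
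\end{itemize}
\end{lemma}

\head{Proof.} We use the maps of a typical point of $\Omega$, composed with a quasi-isometry between $\Lambda$ and $G$. Coboundedness gives the claim about the composites. Let $e^{\nu r}$ bound the size of balls of radius $r\ge1$ in both groups.

Under (E1), the probabilities that $|\phi_\omega(\gamma)|>K|\gamma|$ are summable over $\G$ if $K$ is large. This gives (i). Given $\epsilon>0$, take $t=(2\nu+2)/\epsilon$, and let $C\ge1$ be as in (E1). The probability that some pair with $|\gamma|\le r$ and $d(\gamma,\gamma')\le r/C$ has images more than $\epsilon r$ apart is $O(e^{-r})$. The Borel--Cantelli lemma gives (ii).

Under (E2), the same argument shows that the images of the edges in the ball of radius $r$ have length $O(r^\epsilon)$ for every $\epsilon>0$. Summing along geodesics gives (i) and (ii). \qed

\head{Chain maps.} In this section chains are meant in the sense of homology. Let $C_*$ be the augmented complex of ordered simplices with vertices in $\G$. Let $S_*$ be the simplicial complex of chains of a locally finite triangulation of $G$ by simplices of diameter at most one. Ordering the vertices and applying $\psi$ defines a chain map $\psi_\#:S_*\to C_*$. By Lemma \ref{lem:model}(iii) and induction on the degree, there is a chain map $\phi_\#:C_*\to S_*$ such that $\phi_\#\tau$ is supported within $O(1+\diam\phi(\tau))$ of $\phi(\tau)$. All bounds may depend on the degree.

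Put $T=\psi_\#\phi_\#$. The simplices on any nonempty vertex set form an acyclic complex. So $1-T=\partial J+J\partial$, where $J\tau$ uses only the vertices of $\tau$ and of the chains $T\tau'$ for faces $\tau'\subseteq\tau$. Lemma \ref{lem:control} gives the following, for simplices $\tau$ in the ball of radius $r$.
\begin{itemize}
\item[(a)] $T\tau$ is a combination of simplices of negligible diameter, in a ball whose radius is a control.
\item[(b)] If $\diam\tau$ is at most a given constant, then $J\tau$ is supported within a negligible distance of $\tau$.
\end{itemize}

\begin{lemma}\label{lem:sd}
There is a $\G$-equivariant chain map $\sd:C_*\to C_*$, equal to the identity in degree zero, with the following properties in each degree. The simplices in its image have uniformly bounded diameter, and $\sd\tau$ is supported within $\theta(\diam\tau)$ of $\tau$ for a control $\theta$.
\end{lemma}

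\head{Proof.} Suppose $\sd$ is defined in degrees below $k$. In those degrees $1-\sd=\partial J'+J'\partial$ with $J'$ equivariant. We define $\sd\tau$ for $k$-simplices with first vertex $e$ by induction on $r=\diam\tau$, and extend equivariantly. The cycle $z=\sd\partial\tau$ consists of simplices of bounded diameter, in a ball whose radius is a control of $r$. Let $c_0$ be its cone from $e$. For $r$ below a fixed threshold, put $\sd\tau=c_0$.

For larger $r$ let $c=Tc_0+Jz$, so that $\partial c=z$. By (a) and (b), $c$ lies in a ball of radius $\theta'(r)$ for a control $\theta'$, and its simplices have negligible diameter. If the threshold is large, their diameter is at most $r/2$. So $\sd c$ is already defined, and we put
$$\sd\tau=J'z+\sd c.$$
Its boundary is $(z-\sd z)+\sd z=z$. The simplices of $J'z$ have bounded diameter by equivariance. The radius of the support satisfies $\theta(r)\le\theta'(r)+\theta(r/2)+O(1)$, so it is a control. \qed

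\head{Completing the proof.} Let $z=\partial c$ be a cycle made of simplices of diameter at most $s$. Then $z=\partial(J'z+\sd c)$, and the simplices of this filling have diameter bounded in terms of $s$ and the degree. By Brown's criterion \cite[Theorem 2.2]{Br2}, $\G$ is of type $FP_\infty$.

Suppose $\G$ has a finite classifying space, and let $P_*$ be the cellular chain complex of its universal cover. Choose equivariant augmentation preserving chain maps $i:P_*\to C_*$ and $j:C_*\to P_*$. After precomposing $j$ with $\sd$, we may assume that $j\tau$ is supported within a control of $\diam\tau$ from $\tau$.

Call a homomorphism {\em proper} if each cell occurs in the images of only finitely many cells. The map $\phi_\#i$ sends a cell near $\gamma$ to a chain within a negligible function of $|\gamma|$ from $\phi(\gamma)$. Since $|\gamma|$ is bounded by a control of $|\phi(\gamma)|$, this distance is $o(|\phi(\gamma)|)$. So $\phi_\#i$ is proper, and in the same way so is $j\psi_\#$. By (b), their composite $jTi$ is homotopic to $ji$ by the proper map $jJi$. Finally $ji$ is equivariantly homotopic to the identity.

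All these maps therefore act on finitely supported cochains. The cohomology of such cochains is $H^*(\G,\Z\G)$ for $P_*$, and $H^*_c(G,\Z)$ for $S_*$. So the former is a retract of the latter, and $G$ is diffeomorphic to $\R^n$. \qed

\section{Proof of Theorem \ref{thm:sol}}\label{sec:sol}

Now $G=\Sol$, with multiplication
$$(x,y,z)(x',y',z')=(x+e^zx',\,y+e^{-z}y',\,z+z')$$
and metric $e^{-2z}dx^2+e^{2z}dy^2+dz^2$. The group $D$ consists of the points $a(z)=(0,0,z)$, and $G$ acts on the plane $G/D$ by area preserving affine maps. Condition (E) passes to almost every ergodic component of the coupling. So we may assume that $G$, and hence by Mautner's lemma $D$, is ergodic on $\hat\cY$.

The composite $\Phi$ need not have exponential moments, so it is not clear that areas in its image are integrable. We first obtain a substitute.

\subsection{Filling loops in $\G$}

In this subsection chains have steps of length at most one. The {\em $\psi$-length} of a chain is the sum of the distances between the images of consecutive points.

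\begin{lemma}\label{lem:good}
There are a constant $C_0$ and stationary sets of {\rm $L$-good} points in $G$, with the following properties. The probability on $\hat\cY$ that $e$ is $L$-good tends to one. For large $L$, any two $L$-good points at distance at most $L$ are joined by a chain whose number of steps and $\psi$-length are at most $C_0L$.
\end{lemma}

\head{Proof.} Let $S_L=\{a(z)(x,y,0):|z|\le2L,\ |x|,|y|\le e^{4L}\}$. Left multiplication by an element of length at most $L$ changes $z$ by at most $L$. If the new $z$ is in range, it changes the parameters $x,y$ by at most $e^{3L}$. So $pS_L$ and $p'S_L$ share at least $2/3$ of their volume when $d(p,p')\le L$ and $L$ is large.

Join $e$ to $q\in S_L$ by the following standard chain. Go up to height $6L$ and take one step in the $x$ direction, go down to height $-6L$ and take one step in the $y$ direction, and go up to $q$. The function $p\mapsto\diam\psi(\{p':d(p,p')\le2\})$ is stationary and integrable. The $\psi$-length of the standard chain is at most a constant times the integral of this function over three vertical segments of length $12L$. By the ergodic theorem and stationarity, there is a constant $C$ such that this length is at most $CL$ with probability tending to one, uniformly in $q$.

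Call $p$ $L$-good if this bound holds for the translated chain from $p$ to $pq$, for at least $3/4$ of the $q\in S_L$. Two $L$-good points at distance at most $L$ reach a common point by such chains, because $1/4+1/4<2/3$. \qed

\begin{proposition}\label{prop:dehn}
The group $\G$ is finitely presented, with at most exponential Dehn function.
\end{proposition}

\head{Proof.} It suffices to show that, for large $r$, every loop of length $r$ in the Cayley graph is a product of $e^{O(r)}$ conjugates of loops of length at most $r/2$.

Cut the loop at vertices $\gamma_1,\dots,\gamma_m$ into arcs of length at most $2r/m$, and put $L=r/(10C_0)$. Take $\omega\in\hat\cX$ at random and $g$ uniform in the unit ball, and let $p_i=\phi_\omega(\gamma_i)g$. The distance between cyclically consecutive $p_i$ is $O(r/m)$ in $L^2$. We can therefore fix $m\ge10$, independently of the loop, so that all these distances are at most $L$ with probability at least $1/2$.

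The points $p_i^{-1}\gamma_i^{-1}\omega\in\hat\Omega$ all have the same law, which is absolutely continuous and does not depend on the loop. Hence the following hold with probability tending to one as $r\to\infty$.
\begin{itemize}
\item All the $p_i$ are $L$-good.
\item $d(\gamma_i,\psi_\omega(p_i))\le r/10$ for all $i$.
\item For any fixed $C$, every unit ball within $Cr$ of $p_1$ has an image under $\psi_\omega$ of diameter at most $r/10$.
\end{itemize}
For the last claim, note that $e^{O(r)}$ balls of radius two suffice to test it. By (E), each has probability at most $e^{-tr}$ on $\hat\cY$ of failing, for every $t$ once $r$ is large.

Fix $\omega$ and $g$ with all these properties. Join the $p_i$ by Lemma \ref{lem:good} to form a closed chain with $O(r)$ steps, and translate $p_1$ to $e$. The chain lies in a region $|x|,|y|\le e^{O(r)}$, $|z|\le O(r)$. This region has diameter $O(r)$, and on it the Euclidean and Riemannian metrics differ by a factor $e^{O(r)}$. Coning linearly and subdividing, we fill the chain there by $e^{O(r)}$ triangles of diameter at most one.

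Under $\psi_\omega$ each triangle becomes a loop of length at most $3r/10$. The image of the chain differs from the original loop by $m$ loops, each of length at most $2r/m+3r/10\le r/2$. \qed

\subsection{Areas of quadrilaterals}

Extend $\phi_\omega$ equivariantly to the Cayley graph of $\G$, sending edges to geodesics. For $p,p'\in G$, let $\Phi[p,p']$ be the image under $\phi_\omega$ of an equivariantly chosen geodesic from $\psi_{\omega'}(p)$ to $\psi_{\omega'}(p')$. We make this choice when $p<p'$ in the left invariant lexicographic order on $(z,x,y)$, and use the reversed path otherwise. For $d(p,p')$ bounded, the lengths of these paths are bounded in $L^2$. So Lemma \ref{lem:slope} holds with them in place of geodesics.

For a closed chain $c$, let $\Area(c)$ be the integral of $x\,dy$ over the resulting loop. It is unchanged by left translation of the target.

\begin{lemma}\label{lem:area}
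The areas of triangles of bounded diameter are bounded in $L^1(\Xi)$.
\end{lemma}

\head{Proof.} On a loop of length $l$ in $G$ we have $|\int x\,dy|\le e^{2l}$. So by (E), the image under $\phi_\omega$ of a defining relator of $\G$, based at any vertex, has area bounded in $L^1$. By Proposition \ref{prop:dehn}, the image of a loop of length $r$ has area at most $e^{Cr}$ in $L^1$. For the loop obtained from a triangle by $\psi_{\omega'}$, the length $r$ is independent of $\omega$ and has all exponential moments. \qed

\begin{proposition}\label{prop:affine}
There is a measurable $G\times G$-equivariant map from $\Sigma$ to the group $\mathbf L$ of affine maps of the plane with diagonal or antidiagonal linear part.
\end{proposition}

\head{Proof.} Work on an ergodic component of $\Sigma$, and normalize $\Phi(e)=e$. By Theorem \ref{thm:height}, $A=\pm1$. Composing with the automorphism $(x,y,z)\mapsto(y,x,-z)$ if necessary, we assume $A=1$. Let $f_1,f_2$ be the boundary functions for the actions of $G$ on the $x$ and $y$ axes. By Lemma \ref{lem:boundary} we may write them as $f_1(x)$ and $f_2(y)$, and neither is almost surely constant. We show that they are affine.

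Let $\Pi=[x_0,x_1]\times[y_0,y_1]$ be a rectangle at height zero whose coordinates are fixed multiples of $e^L$. Its {\em quadrilateral} $c_\Pi$ is a closed admissible chain made of four arcs. Each side $y=y_j$ is replaced by an upper arc, which goes up to height $L$, across, and down. Each side $x=x_i$ is replaced by a lower arc through height $-L$. We compute $\Area(c_\Pi)$ in two ways.

First, each arc and its side bound a region in a hyperbolic plane which can be cut into $O(e^L)$ triangles of bounded diameter. Rounding $\Pi$ to a union of unit lattice squares costs $O(e^L)$ more. Lemma \ref{lem:area} and the mean ergodic theorem for horizontal translations by $\Z^2$ give
\begin{equation}\label{eq:area1}
\Area(c_\Pi)=\bar A\,(x_1-x_0)(y_1-y_0)+o_P(e^{2L}),
\end{equation}
where the random variable $\bar A$ does not depend on $\Pi$.

Second, by Lemma \ref{lem:slope} the image loop has length $O_P(L)$, and its heights agree with those of $c_\Pi$ up to $o_P(L)$. So $x$ and $y$ each have total variation at most $e^{L+o_P(L)}$ along it. On the image of an upper arc, $y$ has total variation at most $e^{o_P(L)}$. It stays within $e^{o_P(L)}$ of $f_2(y_j)$, as one sees by evaluating the stationary function $e^{Z(p)}(f_2(p)-y(\Phi(p)))$ at a corner of $\Pi$. In the same way, on the image of a lower arc $x$ stays within $e^{o_P(L)}$ of $f_1(x_i)$. Integrating $(x-f_1(x_0))\,dy$ over the four arcs gives
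\begin{equation}\label{eq:area2}
\Area(c_\Pi)=(f_1(x_1)-f_1(x_0))(f_2(y_1)-f_2(y_0))+o_P(e^{2L}).
\end{equation}

Fix $r,s,t\in\R$. Let $U_1,U_2$ be the stationary functions with
$$U_1(e)=f_1(r+s)-f_1(r)-f_1(s)+f_1(0),\qquad U_2(e)=f_2(t)-f_2(0).$$
Apply (\ref{eq:area1}) and (\ref{eq:area2}) to $[0,se^L]\times[0,te^L]$ and to its translate by $(re^L,0)$, and subtract. We obtain
$$e^{Z(a(L))-Z(a(-L))}\,U_1(a(L))\,U_2(a(-L))=o_P(e^{2L}).$$
The exponent on the left is $2L+O_P(1)$ by Theorem \ref{thm:height}. So $U_1(a(L))U_2(a(-L))$ tends to zero in probability. Averaging over real $L$ and using the ergodicity of $D$, we find that
$$P(|U_1(e)|>\delta)\,P(|U_2(e)|>\delta)=0\qquad\text{for every }\delta>0.$$
We can choose $t$ so that $U_2(e)$ is not almost surely zero. Then $U_1(e)=0$ almost surely, for all $r$ and $s$.

By Fubini's theorem, $f_1-f_1(0)$ is almost surely a measurable function which is additive almost everywhere. So $f_1$ agrees almost everywhere with an affine function. Vanishing of its slope is an invariant event, and so has probability zero. The same holds for $f_2$ by symmetry. The required map is $(f_1,f_2)$, followed by the interchange of coordinates on the components where $A=-1$. It is measurable and equivariant by the definition of the boundary functions. \qed

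\subsection{Completing the proof of Theorem \ref{thm:sol}}

By Proposition \ref{prop:affine} and Lemma \ref{lem:furman}, there are a homomorphism $\varrho:\G\to\mathbf L$ and a map $\Theta:\hat\Omega\to\mathbf L$ with
$$\Theta(g\gamma\omega)=g\Theta(\omega)\varrho(\gamma)^{-1}.$$
Here $G$ is a closed normal subgroup of $\mathbf L$. For compact $B\subset\mathbf L$, the set $\Theta^{-1}(B)$ meets each $G$-orbit in volume at most $\Vol(G\cap BB^{-1})$, so it has finite measure. This measure is also
$$\int_{\hat\cY}\#\{\gamma:\Theta(\omega)\varrho(\gamma)^{-1}\in B\}\,d\omega.$$
Letting $B$ exhaust $\mathbf L$, we see that $\varrho$ has finite kernel and discrete image.

The function $|\det\Theta|$ pushes the measure on $\hat\cX$ to a finite measure on $(0,\infty)$ invariant under multiplication by each $|\det\varrho(\gamma)|$. So $\varrho(\G)$ lies in the area preserving subgroup of $\mathbf L$, in which $G$ has index eight.

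Finally, $\Theta$ pushes the measure on $\hat\cY$ to a finite $G$-invariant measure on $\mathbf L/\varrho(\G)$. The $G$-orbits there are closed, so one of them carries such a measure. Hence $\varrho(\G)\cap G$ is a lattice in $\Sol$. Its preimage in $\G$ is finite-by-polycyclic, and so has a torsion-free subgroup of finite index. This subgroup is mapped by $\varrho$ isomorphically onto a lattice in $\Sol$. \qed

\end{document}
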